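\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thmn}{Theorem}
\newtheorem{corn}[thmn]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\cc}{\mathfrak c}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Bounded lacunary sums and absolutely normal numbers of small discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are real numbers $x$ such that, in every integer base $b\ge2$, the first $N$ terms of the sequence $(b^kx)$ modulo one have discrepancy $O((\log N)^{5/2}\log\log N/N)$. This is optimal up to logarithmic factors, and improves the bound $O(N^{-1/2})$ known for absolutely normal numbers. Such numbers form a set of Hausdorff dimension one, and they can be chosen to satisfy a similar estimate in every real algebraic base.
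\end{abstract}

\section{Introduction and main results}

Normal numbers go back to Borel (1909), who showed that in almost every real number all blocks of digits of a given length appear with the same frequency, whatever the base. His argument gave no example. Champernowne's number $0.123456789101112\ldots$ (1933) is normal in base ten. Numbers which are normal in all integer bases, called \textbf{absolutely normal}, were described by Sierpi\'nski and by Lebesgue in 1917, and in algorithmic form by Turing. Later work turned to the speed at which the frequencies converge. The history is told in \cite{Bu}.

This speed is measured as follows. For $\beta>1$, $x\in\R$ and a finite set $S$ of integers, put
$$
\Delta_\beta(x,S)=\sup_J\big|\,\#\{k\in S:\ \beta^kx\in J \ (\mathrm{mod}\ 1)\}-|J|\,\#S\,\big| ,
$$
where $J$ runs over the arcs of $\R/\Z$ and $|J|$ is the length of $J$. The \textbf{discrepancy} of $x$ in base $\beta$ is
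$$
D_N(\beta,x)=\frac1N\,\Delta_\beta(x,\{0,\dots,N-1\}).
$$
A number $x$ is normal in an integer base $b$ exactly when $D_N(b,x)\to0$. By a theorem of Philipp \cite{Ph}, the upper limit of $D_N(b,x)\sqrt{N/\log\log N}$ is positive and finite for almost every $x$. By a theorem of Schmidt \cite{Sc}, there is an absolute constant $c>0$ such that every sequence has discrepancy at least $c\log N/N$ for infinitely many $N$. Korobov \cite{Ko} asked in 1955 how small the discrepancy of a normal number can be. For one base, the record is due to Levin \cite{L2}.

\medskip
\noindent\textbf{Theorem A} (Levin, 1999). \emph{For each integer $b\ge2$ there is a number $x$ with $D_N(b,x)=O((\log N)^2/N)$.}
\medskip

The digits of Levin's number are produced by linear algebra modulo $b$, which gives no information about unrelated bases. For all bases at once, Levin \cite{L1} had obtained the bound $O((\log N)^3N^{-1/2})$ in 1979. The best result known to us is the following one, from \cite{ABSS}.

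\medskip
\noindent\textbf{Theorem B} (Aistleitner, Becher, Scheerer and Slaman, 2017). \emph{There is a number $x$ such that $D_N(b,x)=O_b(N^{-1/2})$ for every integer $b\ge2$.}
\medskip

This leaves a gap of a full power $N^{1/2}$ between Theorem B and Schmidt's bound; see \cite{ABSS} and \cite{ABT} for discussions of the problem. As far as we know, it has been open whether the exponent $1/2$ can be improved even for the two bases $2$ and $3$. We show that the correct exponent for absolutely normal numbers is $1$.

The proof has two steps: (i) show that vector-valued sums $\sum_k u(\beta^kx)$ can be kept small, for several bases at once, on a large set of points $x$; (ii) encode all the arcs in one function $u$ at a small cost.

The idea for (i) comes from the boundary behaviour of Bloch functions. Extending a theorem of Makarov \cite{Ma}, Donaire, Llorente and Nicolau \cite{DLN} proved the next result. They call the gradient of a harmonic function $F$ in $\R^{d+1}_+$ weakly quasiregular if, on every Carleson box of a fixed shape, the integrals of $|(HF)e|^2$ are comparable for all unit vectors $e$. Here $HF$ is the Hessian.

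\medskip
\noindent\textbf{Theorem C} (Donaire, Llorente and Nicolau, 2012). \emph{Suppose that $y\|HF(x,y)\|$ is bounded and that $\nabla F$ is weakly quasiregular. Then the points $x$ for which $\nabla F(x,y)$ stays bounded as $y\to0$ form a set of Hausdorff dimension $d$ in every cube.}
\medskip

Their proof passes from one generation of cubes to the next, favouring the cubes on which $\nabla F$ moves back towards the origin. This is possible because $\nabla F$ oscillates by a comparable amount in every direction. For Weierstrass series, whose gradients are sums of the kind in (i), they deduce this nondegeneracy at all scales from self-similarity.

We follow the same plan, but our target space has dimension as large as a power of $N$, so the estimates must not depend on it. We therefore replace the selection of cubes by a linear change of their weights. This feedback rule, and the way we estimate its tails, are adapted from the self-balancing walk of Alweiss, Liu and Sawhney \cite{ALS}. Density feedback had been used earlier by Dwivedi, Feldheim, Gurel-Gurevich and Ramdas \cite{DFGR} to reduce the discrepancy of independent samples. In our problem the increments depend on all earlier choices, and different bases can resonate. The place of weak quasiregularity is taken by Proposition \ref{blocks}: in every range of scales there is a window free of resonances, whose covariance does not depend on the past and dominates that of any other block in every direction.

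A dyadic interval of generation $t$ is an interval $[m2^{-t},(m+1)2^{-t})$ with $m\in\Z$.

\begin{thmn}\label{T1}
Let $\B$ be a finite set of real algebraic numbers greater than $1$. There are constants $C$ and $K_0$, depending only on $\B$, with the following property. Let $K\ge K_0$ be an integer. For each $\beta\in\B$, let $u_\beta$ be a $1$-periodic trigonometric polynomial of mean zero and degree at most $2^K$, with values in a finite-dimensional Euclidean space $E_\beta$, such that
\begin{equation}\label{hyp}
\Big|\sum_{k=0}^{m-1}u_\beta(\beta^ky)\Big|\le1\qquad(y\in\R,\ 1\le m\le K).
\end{equation}
Let $\Theta_\beta\subset E_\beta$ have at most $2^K$ elements. Let $0\le T<T'\le2^K$ be integers and let $I$ be a dyadic interval of generation $T$. Then there is a probability measure $\nu$ on $I$, with constant density on each dyadic interval of generation $T'$, such that:
\begin{enumerate}
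\item $\nu(J)\le2^{1+(t-T)/K}|J|/|I|$ for every dyadic $J\subset I$ of generation $t\le T'$.
\item For all $x\in\operatorname{supp}\nu$, $\beta\in\B$, $\theta\in\Theta_\beta$ and real $t\in[T,T']$,
$$
\Big|\sum_{k:\ 2^T\le\beta^k<2^t}\ip{\theta}{u_\beta(\beta^kx)}\Big|\le CK|\theta| .
$$
\end{enumerate}
\end{thmn}

The simplest choice of $u_\beta$ in step (ii) already goes far below the square root.

\begin{corn}\label{C2}
Let $\B$ be a finite set of real algebraic numbers greater than $1$. Every interval contains a compact set of Hausdorff dimension one at whose points $D_N(\beta,x)=O((\log N)^3/N)$ for all $\beta\in\B$.
\end{corn}

A more careful choice for integer bases, together with a diagonal argument, gives the main theorem.

\begin{thmn}\label{T3}
Every interval contains a compact set $\mathcal K$ of Hausdorff dimension one with the following property. For each real algebraic number $\beta>1$ there is $N_0$ such that, for all $x\in\mathcal K$ and $N\ge N_0$:
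\begin{enumerate}
\item If $\beta$ is an integer, then
$$
D_N(\beta,x)\le\frac{(\log N)^{5/2}\log\log N}{N}.
$$
\item In every case,
$$
D_N(\beta,x)\le\frac{(\log N)^{3}\log\log N}{N}.
$$
\end{enumerate}
\end{thmn}

Part 1 should be compared with Theorem B. By Schmidt's theorem, only the logarithmic factor can be improved. We do not determine that factor, and for a single integer base Theorem A remains better. Bounds of the form $(\log N)^C/N$ for a single hyperbolic matrix acting on a torus are due to Levin and Volinsky \cite{LV}, but we know of no earlier bound of this form for a base such as $3/2$.

Section 2 deals with the separation of frequencies. Section 3 uses it to obtain the nondegeneracy condition. The measure is built in Section 4 and Theorem \ref{T1} is proved in Section 5. Section 6 carries out step (ii). Corollary \ref{C2} and Theorem \ref{T3} are proved in Section 7, and Section 8 lists some open questions.

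\section{Some properties of the frequencies}

In Sections 2--5 the set $\B$ is fixed, and $C$, $c$ denote positive constants which depend only on $\B$. Let $\mathbb F$ be a real number field containing $\B$, of degree $d$. We need four standard facts about the absolute logarithmic Weil height $\hgt$ on $\mathbb F^\times$; see \cite[Chapter 1]{BG}.
\begin{itemize}
\item $\hgt(\alpha)=\sum_vc_v\big|\log|\alpha|_v\big|$, where $v$ runs over the places of $\mathbb F$ and the weights $c_v$ are positive.
\item Consequently $\hgt(\alpha\alpha')\le\hgt(\alpha)+\hgt(\alpha')$ and $\hgt(\alpha^k)=|k|\hgt(\alpha)$. Also $\hgt(h)=\log|h|$ for nonzero integers $h$.
\item Only finitely many elements of $\mathbb F^\times$ have height below a given bound (Northcott).
\item If $\alpha\ne1$, then (Liouville)
\begin{equation}\label{liou}
|\alpha-1|\ge\big(2\exp\hgt(\alpha)\big)^{-d}.
\end{equation}
\end{itemize}

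Say that $\beta,\beta'\in\B$ are in the same \emph{class} if $\log\beta/\log\beta'$ is rational. For a class $\cc$ and an integer $K\ge1$, put
$$
\Lambda_\cc=\{h\beta^k:\ \beta\in\cc,\ h,k\in\Z,\ 0<|h|\le2^K\}.
$$

\begin{lem}\label{norm}
If $\beta,\beta'\in\B$ are in different classes, then $\hgt(\beta^i\beta'^j)\ge c(|i|+|j|)$ for all $i,j\in\Z$.
\end{lem}

\begin{proof}
The expression $\sum_vc_v\big|i\log|\beta|_v+j\log|\beta'|_v\big|$ defines a seminorm of $(i,j)\in\R^2$. If it vanished on a line, it would be bounded on the infinitely many lattice points within distance $1$ of that line. The corresponding numbers $\beta^i\beta'^j$ are distinct, and this contradicts Northcott's theorem. So the seminorm is a norm.
\end{proof}

\begin{lem}\label{same}
There is a constant $C_0$ such that $|\xi-\xi'|\ge2^{-C_0K}|\xi|$ whenever $\xi$, $\xi'$ are distinct elements of the same set $\Lambda_\cc$.
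\end{lem}

\begin{proof}
We may assume that $1/2\le\xi'/\xi\le2$. Write $\xi'/\xi=(h'/h)\alpha$ with $\alpha=\beta'^{k'}\beta^{-k}$ and $\beta,\beta'\in\cc$. Then $|\log\alpha|\le(K+1)\log2$. Since $\alpha$ is a rational power of $\beta$, its height is $|\log\alpha|\hgt(\beta)/\log\beta$. Hence $\hgt(\xi'/\xi)\le CK$, and \eqref{liou} applies.
\end{proof}

Frequencies from different classes may be much closer than this. The next lemma shows that this happens rarely.

\begin{lem}\label{window}
There is a constant $A_0$ such that, if $A\ge A_0$, every interval of length $AK/3$ contains an interval $[\sigma,\sigma+K]$ with the following property. If $\cc\ne\cc'$, $\xi\in\Lambda_\cc$, $\xi'\in\Lambda_{\cc'}$ and $2^\sigma\le|\xi|\le2^{\sigma+K}$, then
$$
|\xi-\xi'|>2^{-AK/2}|\xi| .
$$
\end{lem}

\begin{proof}
The constants in this proof do not depend on $A$. Take $A\ge9$ and a subinterval $L$ of length $\sqrt A\,K$. Fix $\beta,\beta'$ in different classes. Suppose that $\xi_i=h_i\beta^{k_i}$ and $\xi_i'=h_i'\beta'^{k_i'}$, with $0<|h_i|,|h_i'|\le2^K$, satisfy
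$$
\log_2|\xi_i|\in L,\qquad|\xi_i'/\xi_i-1|\le2^{-AK/2}\qquad(i=1,2).
$$
Then $|k_1-k_2|+|k_1'-k_2'|\le C\sqrt A\,K$. So the number
$$
\alpha=\frac{\xi_1'\xi_2}{\xi_1\xi_2'}=\frac{h_1'h_2}{h_1h_2'}\,\beta^{k_2-k_1}\beta'^{\,k_1'-k_2'}
$$
has height at most $C\sqrt A\,K$, while $|\alpha-1|\le4\cdot2^{-AK/2}$. If $A$ is large, \eqref{liou} forces $\alpha=1$. It follows that $\beta^{k_2-k_1}\beta'^{\,k_1'-k_2'}$ has height at most $4K\log2$. By Lemma \ref{norm}, $|k_1-k_2|\le CK$, and therefore $\big|\log_2|\xi_1/\xi_2|\big|\le CK$.

Thus the values $\log_2|\xi|\in L$ that we must avoid lie in at most $(\#\B)^2$ intervals of length $CK$. If $A$ is large, their complement in $L$ contains a closed interval of length $K$.
\end{proof}

From now on we fix an integer $A\ge\max\{A_0,2C_0,48\}$. It depends only on $\B$, so the constants below may depend on it.

\section{A nondegeneracy condition for blocks of the series}

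Let $K$, $u_\beta$ and $T$ be as in Theorem \ref{T1}, with $K$ large. We regard all the $u_\beta$ as taking values in $E=\bigoplus_\beta E_\beta$, and extend the inner product of $E$ bilinearly to its complexification. Write $e(x)=\exp(2\pi ix)$. Splitting a sum into pieces with at most $K$ terms, we get from \eqref{hyp} that
\begin{equation}\label{runs}
\Big|\sum_{k\in S}u_\beta(\beta^kx)\Big|\le1+\frac{\#S}{K}
\end{equation}
for every finite set $S$ of consecutive integers. Also $|\widehat u_\beta(h)|\le1$.

For a class $\cc$, let $a_\cc(\xi)$ be the sum of $\widehat u_\beta(h)$ over all triples $(\beta,h,k)$ with $\beta\in\cc$ and $h\beta^k=\xi$. These are the coefficients of the formal series $\sum_{\beta\in\cc}\sum_{k\in\Z}u_\beta(\beta^kx)$, and they vanish outside $\Lambda_\cc$. Let $\gamma_\cc>1$ be a common power of the elements of $\cc$. Then
\begin{equation}\label{selfsim}
a_\cc(-\xi)=\overline{a_\cc(\xi)},\qquad a_\cc(\gamma_\cc\xi)=a_\cc(\xi).
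\end{equation}

Fix a smooth even function $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. For $s\le t$ put $\psi_{s,t}(\xi)=\chi(2^{-t}\xi)-\chi(2^{-s}\xi)$. This function takes values in $[0,1]$. It vanishes unless $2^s\le|\xi|\le2^{t+1}$, and it equals $1$ when $2^{s+1}\le|\xi|\le2^t$. Define
$$
G_{s,t}(x)=\sum_\cc\sum_\xi\psi_{s,t}(\xi)\,a_\cc(\xi)\,e(\xi x).
$$
This is a finite sum with values in $E$, and $G_{s,t}+G_{t,t'}=G_{s,t'}$.

\begin{lem}\label{compare}
The $E_\beta$-component of $G_{s,t}(x)$ differs by at most $C$ from the sum of $u_\beta(\beta^kx)$ over $2^s\le\beta^k<2^t$. In particular, $|G_{s,t}|\le C(1+(t-s)/K)$.
\end{lem}

\begin{proof}
The multiplier $\psi_{s,t}$ acts by convolution with a function of $L^1$ norm at most $C$. It annihilates $u_\beta(\beta^kx)$ unless $2^{s-K}\le\beta^k\le2^{t+1}$, and leaves it unchanged if $2^{s+1}\le\beta^k\le2^{t-K}$. After the unchanged terms are cancelled, each of the two sums consists of at most two runs of at most $CK$ consecutive indices. Both assertions now follow from \eqref{runs}.
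\end{proof}

Put
$$
R=AK,\qquad\eta=2^{-R/4}\le2^{-12K},\qquad t_j=T+(j+1)R\quad(j\ge-1).
$$
Let $\F_j$ be the $\sigma$-algebra generated by the dyadic intervals of generation $t_j$, and let $\E_j$ denote averaging over these intervals with respect to Lebesgue measure. For each $j\ge0$, Lemma \ref{window} gives an interval $[\sigma_j,\sigma_j+K]\subset[t_j+R/3,\,t_j+2R/3]$. We define the \emph{block} $V_j$ and its \emph{window} $w_j$ by
$$
V_j=G_{t_j,t_{j+1}},\qquad w_j=G_{\sigma_j,\sigma_j+K-1}.
$$
The covariance operator $\Gamma_j$ of the window is given by
$$
\Gamma_j\theta=\sum_\cc\sum_\xi\psi_{\sigma_j,\sigma_j+K-1}(\xi)\,\overline{\ip{\theta}{a_\cc(\xi)}}\,a_\cc(\xi)\qquad(\theta\in E).
$$
By \eqref{selfsim} it maps $E$ to $E$. It is symmetric and positive semidefinite, and it does not depend on $x$.

\begin{prop}\label{blocks}
There is a constant $C_1\ge1$ such that, for large $K$, all $j,l\ge0$ and all $\theta\in E$, the following hold at every point.
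\begin{enumerate}
\item The four quantities $|V_j-\E_{j+2}V_j|$, $|\E_{j-1}V_j|$, $|w_j-\E_{j+1}w_j|$ and $|\E_jw_j|$ are at most $\eta$.
\item If $|l-j|\le1$, then $\big|\E_{l-1}\big[\ip{\theta}{w_j}V_l\big]-\delta_{lj}\Gamma_j\theta\big|\le\eta|\theta|$.
\item $|V_j|$, $|w_j|$ and $\|\Gamma_j\|$ are at most $C_1$.
\item $\E_{l-1}\big[\ip{\theta}{V_l}^2\big]\le C_1\ip{\Gamma_j\theta}{\theta}+\eta|\theta|^2$.
\end{enumerate}
\end{prop}

\begin{proof}
At most $CK2^K$ triples $(\beta,h,k)$ contribute to a block or a window. So the norms of its coefficients add up to at most $4^K$. We shall also use that the mean of $e(\xi x)$ over an interval of length $2^{-t}$ has modulus at most $2^t/|\xi|$.

The frequencies of $V_j$ have modulus in $[2^{t_j},2^{t_{j+1}+1}]$, and those of $w_j$ have modulus in $[2^{t_j+R/3},2^{t_j+2R/3}]$. Bounding derivatives and means term by term, we see that each quantity in part 1 is at most $4\pi4^K2^{-R/3}\le\eta$.

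For part 2, replace the real function $\ip{\theta}{w_j}$ by its complex conjugate and expand the product. The terms have frequencies $\xi'-\xi$, where $\xi\in\Lambda_\cc$ comes from $w_j$ and $\xi'\in\Lambda_{\cc'}$ comes from $V_l$. On the frequencies of $w_j$ we have $\psi_{t_l,t_{l+1}}=\delta_{lj}$. So the terms with $(\cc,\xi)=(\cc',\xi')$ add up to $\delta_{lj}\Gamma_j\theta$. In every other term,
\begin{equation}\label{gap}
|\xi'-\xi|\ge2^{t_{l-1}+R/2}.
\end{equation}
Indeed, if $l\le j$ then Lemmas \ref{same} and \ref{window} give $|\xi'-\xi|\ge2^{-R/2}|\xi|\ge2^{t_j-R/2}$. If $l=j+1$ then $|\xi'-\xi|\ge|\xi'|/2\ge2^{t_j+R-1}$. These terms therefore contribute at most $16^K2^{-R/2}|\theta|\le\eta|\theta|$.

In part 3, the bounds for $V_j$ and $w_j$ come from Lemma \ref{compare}. The bound for $\Gamma_j$ then follows from part 2 with $l=j$.

For part 4, note that by \eqref{selfsim} the sum
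$$
Q_\cc(\theta)=\sum_{r\le|\xi|<\gamma_\cc r}|\ip{\theta}{a_\cc(\xi)}|^2
$$
does not depend on $r>0$. Split $V_l$ according to the classes and apply the Cauchy--Schwarz inequality. By Lemma \ref{same}, two distinct frequencies of $V_l$ in the same class satisfy \eqref{gap}. Hence
$$
\E_{l-1}\big[\ip{\theta}{V_l}^2\big]\le CR\sum_\cc Q_\cc(\theta)+C16^K2^{-R/2}|\theta|^2 .
$$
The multiplier defining $\Gamma_j$ equals $1$ for $2^{\sigma_j+1}\le|\xi|\le2^{\sigma_j+K-1}$. So for large $K$ we have $\ip{\Gamma_j\theta}{\theta}\ge cK\sum_\cc Q_\cc(\theta)$, and part 4 follows.
\end{proof}

We also need to know that a window takes few essentially different values.

\begin{lem}\label{net}
For each $j\ge0$ there is a set $\Omega_j\subset w_j(\R)$, with at most $2^{CK}$ elements, such that every value of $w_j$ is within $4^{-K}$ of $\Omega_j$.
\end{lem}

\begin{proof}
Fix $\beta\in\B$, of degree $d_\beta$, and a positive integer $q$ such that $\alpha=q\beta$ is an algebraic integer. The $E_\beta$-component of $w_j(y)$ involves only frequencies $h\beta^{k_0+l}$ with $|h|\le2^K$ and $0\le l\le m$, for some $k_0$ and some $m\le CK$. The minimal polynomial of $\alpha$ gives $\alpha^l=\sum_{0\le p<d_\beta}n_{lp}\alpha^p$, with integers $|n_{lp}|\le2^{CK}$. Thus
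$$
\beta^{k_0+l}y=\sum_{0\le p<d_\beta}q^{m-l}n_{lp}\,z_p,\qquad z_p=q^{-m}\alpha^p\beta^{k_0}y .
$$
Doing this for every $\beta$, we can write $w_j(y)=P(z(y))$. Here $z(y)$ lies in a torus of dimension $\sum_\beta d_\beta$, and $P$ is a trigonometric polynomial on that torus with Lipschitz constant at most $2^{CK}$. Divide the torus into at most $2^{CK}$ cubes on which $P$ oscillates by at most $4^{-K}$. Choose one value of $w_j$ for each cube that $z(y)$ visits.
\end{proof}

\section{On the boundedness of the partial sums}

Let $I$ and $T'$ be as in Theorem \ref{T1}. If $T'<t_6$, normalized Lebesgue measure on $I$ satisfies the theorem, by \eqref{runs}. So we assume that $T'\ge t_6$, and let $n\ge1$ be the largest integer with $t_{5n+1}\le T'$. Note that $5n\le2^K$. Put
$$
X_j=\E_{j+2}V_j,\qquad W_j=\E_{j+1}w_j-\E_jw_j,\qquad S_i=\sum_{0\le j<5i}X_j\quad(0\le i\le n).
$$
By Proposition \ref{blocks},
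\begin{equation}\label{approx}
|X_j|\le C_1,\qquad|X_j-V_j|\le\eta,\qquad|W_j-w_j|\le2\eta,\qquad|S_i|\le C_12^K .
\end{equation}
The function $S_i$ is $\F_{5i+1}$-measurable.

We use one window in every five blocks to push $S_i$ back towards the origin. Let $0<\lambda\le1/C_1$ be a parameter, to be fixed in Section 5. For $0\le i<n$, put $\varepsilon_i(x)=1$ if
\begin{equation}\label{switch}
\lambda\sup_{y\in\R}|\ip{S_i(x)}{W_{5i+3}(y)}|\le\frac12,
\end{equation}
and $\varepsilon_i(x)=0$ otherwise. Define
$$
\rho_i=1-\lambda\varepsilon_i\ip{S_i}{W_{5i+3}},\qquad d\mu=\frac{\mathbf 1_I}{|I|}\prod_{0\le i<n}\rho_i\;dx .
$$
Then $1/2\le\rho_i\le3/2$, the function $\rho_i$ is $\F_{5i+4}$-measurable, and $\E_{5i+3}\rho_i=1$. So $\mu$ is a probability measure. Let $J\subset I$ be dyadic of generation $t$. In computing $\mu(J)$, the factors with $t_{5i+3}\ge t$ integrate out, and there are at most $(t-T)/K$ others. Therefore
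\begin{equation}\label{mass}
\mu(J)\le2^{(t-T)/K}|J|/|I| .
\end{equation}

Write $\E^\mu_j$ for conditional expectation on $\F_j$ with respect to $\mu$, and put
$$
Z_j=X_j-\E^\mu_{j-1}X_j\qquad(0\le j<5n).
$$
Thus $Z_j$ is $\F_{j+2}$-measurable, $\E^\mu_{j-1}Z_j=0$ and $|Z_j|\le2C_1$.

\begin{prop}\label{recursion}
Let $K$ be large and $0\le i<n$.
\begin{enumerate}
\item For $5i\le j\le5i+4$ and $\theta\in E$,
$$
\E^\mu_{j-1}\big[\ip{\theta}{Z_j}^2\big]\le2C_1\ip{\Gamma_{5i+3}\theta}{\theta}+2\eta|\theta|^2 .
$$
\item There is a function $r_i$ with $|r_i|\le4^{-K}$ such that
$$
S_{i+1}=(\Id-\lambda\varepsilon_i\Gamma_{5i+3})S_i+\sum_{j=5i}^{5i+4}Z_j+r_i .
$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $5i\le j\le5i+4$ and let $f$ be $\F_{j+2}$-measurable. The factors $\rho_{i'}$ with $5i'+4\le j-1$ are $\F_{j-1}$-measurable, and those with $5i'+3\ge j+2$ integrate out. Hence
\begin{equation}\label{cond}
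\E^\mu_{j-1}f=
\begin{cases}
\E_{j-1}f&\text{if } j=5i,\ 5i+1,\\
\E_{j-1}[f\rho_i]&\text{if } j=5i+2,\ 5i+3,\ 5i+4.
\end{cases}
\end{equation}
By \eqref{cond} and Jensen's inequality,
$$
\E^\mu_{j-1}\big[\ip{\theta}{Z_j}^2\big]\le\tfrac32\,\E_{j-1}\big[\ip{\theta}{X_j}^2\big]\le\tfrac32\,\E_{j-1}\big[\ip{\theta}{V_j}^2\big].
$$
Part 1 now follows from part 4 of Proposition \ref{blocks}.

In the first case of \eqref{cond} we have $|\E^\mu_{j-1}X_j|=|\E_{j-1}V_j|\le\eta$. In the second case, $S_i$ and $\varepsilon_i$ are $\F_{j-1}$-measurable, and
$$
\E^\mu_{j-1}X_j=\E_{j-1}V_j-\lambda\varepsilon_i\,\E_{j-1}\big[\ip{S_i}{W_{5i+3}}X_j\big].
$$
Use \eqref{approx} to replace $W_{5i+3}$ by $w_{5i+3}$ and $X_j$ by $V_j$. Then apply part 2 of Proposition \ref{blocks} on each atom of $\F_{j-1}$, with $\theta=S_i$. In both cases we obtain
$$
\big|\E^\mu_{j-1}X_j+\delta_{j,5i+3}\,\lambda\varepsilon_i\Gamma_{5i+3}S_i\big|\le C2^K\eta .
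$$
Adding over the five values of $j$ gives part 2.
\end{proof}

We compare $S_i$ with the solution of the corresponding linear recursion:
$$
\widetilde S_0=0,\qquad\widetilde S_{i+1}=(\Id-\lambda\Gamma_{5i+3})\widetilde S_i+\sum_{j=5i}^{5i+4}Z_j .
$$

\begin{lem}\label{tail}
Let $K$ be large. For every unit vector $\theta\in E$, every $0<\delta\le1$ and every $i\le n$,
$$
\mu\big\{|\ip{\theta}{\widetilde S_i}|>5\delta/\lambda\big\}\le10\exp\Big(-\frac{\delta^2}{16C_1\lambda}\Big).
$$
\end{lem}

\begin{proof}
We may assume $i\ge1$. Put $\theta_{i-1}=\theta$ and $\theta_{l-1}=(\Id-\lambda\Gamma_{5l+3})\theta_l$ for $l=i-1,\dots,0$. These vectors do not depend on $x$. Since the operators $\Gamma_j$ are symmetric,
$$
\ip{\theta}{\widetilde S_i}=\sum_{q=0}^4Y_q,\qquad Y_q=\sum_{l=0}^{i-1}\ip{\theta_l}{Z_{5l+q}} .
$$
From $0\le\lambda\Gamma_j\le\Id$ we get $(\Id-\lambda\Gamma_j)^2\le\Id-\lambda\Gamma_j$. Hence
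$$
\lambda\ip{\Gamma_{5l+3}\theta_l}{\theta_l}\le|\theta_l|^2-|\theta_{l-1}|^2 .
$$
So $|\theta_l|\le1$ for all $l$, and $\sum_l\ip{\Gamma_{5l+3}\theta_l}{\theta_l}\le1/\lambda$.

For fixed $q$, the terms of $Y_q$ are martingale differences with respect to $\mu$ and the filtration $(\F_{5l+q-1})_l$. They are bounded by $2C_1$. By Proposition \ref{recursion}, their conditional variances are bounded by constants whose sum is at most $2C_1/\lambda+2n\eta\le4C_1/\lambda$. Take $z=\delta/(8C_1)$. Applying the inequality $\exp s\le1+s+s^2$, valid for $|s|\le1$, to one term at a time, we find
$$
\int\exp(\pm zY_q)\,d\mu\le\exp(4C_1z^2/\lambda).
$$
Markov's inequality gives $\mu\{|Y_q|>\delta/\lambda\}\le2\exp(-\delta^2/(16C_1\lambda))$. Now add over $q$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Let $\Theta$ be the union of the sets $\Theta_\beta$ and of the sets $\Omega_{5i+3}$, $0\le i<n$. It has at most $2^{CK}$ elements. Fix $\delta=1/(20C_1)$ and take $\lambda=c_1/K$. Let $\mathcal G$ be the set of points of $I$ at which
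\begin{equation}\label{good}
|\ip{\theta}{\widetilde S_i}|\le\frac{5\delta}{\lambda}|\theta|\qquad\text{for all }\theta\in\Theta,\ 0\le i\le n .
\end{equation}
There are at most $2^{CK}$ conditions here, with $C$ independent of $c_1$. By Lemma \ref{tail}, we can choose $c_1>0$, depending only on $\B$, so that $\mu(\mathcal G)\ge1/2$ for all large $K$.

Let $\nu$ be the normalized restriction of $\mu$ to $\mathcal G$. Its density is $\F_{5n+1}$-measurable, and hence constant on the dyadic intervals of generation $T'$. Part 1 of the theorem follows from \eqref{mass}.

We claim that all the $\varepsilon_i$ equal $1$ on $\mathcal G$. Suppose that $\varepsilon_0=\dots=\varepsilon_{i-1}=1$ at a point of $\mathcal G$. The operators $\Id-\lambda\Gamma_j$ are contractions, so Proposition \ref{recursion} gives
\begin{equation}\label{close}
|S_i-\widetilde S_i|\le i\,4^{-K}\le1
\end{equation}
at that point. Suppose $i<n$. Any value $W_{5i+3}(y)$ is within $4^{-K}+2\eta$ of some $\omega\in\Omega_{5i+3}$, and $|\omega|\le C_1$. By \eqref{good}, \eqref{close} and \eqref{approx},
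$$
\lambda|\ip{S_i}{W_{5i+3}(y)}|\le5\delta C_1+\lambda C_1+\lambda C_12^K(4^{-K}+2\eta)\le\frac14+2\lambda C_1 .
$$
For large $K$ this is at most $1/2$. So \eqref{switch} holds and $\varepsilon_i=1$. The claim follows by induction, and \eqref{close} holds on $\mathcal G$ for all $i\le n$.

By \eqref{approx}, we also have $|S_i-G_{t_0,t_{5i}}|\le2^K\eta\le1$. Consequently
$$
|\ip{\theta}{G_{t_0,t_{5i}}(x)}|\le CK|\theta|\qquad(x\in\mathcal G,\ \theta\in\Theta_\beta,\ 0\le i\le n).
$$
Given $t\in[T,T']$, choose $i\le n$ with $|t-t_{5i}|\le6R$, and recall that $t_0=T+R$. By Lemma \ref{compare} and \eqref{runs}, the sum of $u_\beta(\beta^kx)$ over $2^T\le\beta^k<2^t$ differs by at most $C$ from the $E_\beta$-component of $G_{t_0,t_{5i}}(x)$. This proves part 2 on $\mathcal G$, and by continuity on the support of $\nu$. \qed

\section{Some estimates for the discrepancy}

We now write smoothed indicator functions of arcs as $\ip{\theta}{u}$, where $u$ satisfies \eqref{hyp} and $|\theta|$ is as small as we can make it. Factorizations of this kind are a standard tool in combinatorial discrepancy; see \cite{MNT}.

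Let $M$ be a large integer, and put $K=7M$ and $H=2^K$. Let
$$
\Phi(z)=\frac1H\Big(\frac{\sin\pi Hz}{\sin\pi z}\Big)^2
$$
be the Fej\'er kernel on $\R/\Z$. It is nonnegative, has integral $1$ and degree less than $H$, and its mass outside $[-s,s]$ is at most $1/(Hs)$.

If the base $\beta$ is not an integer, put $g=4^M$. If it is an integer $b$, put $g=b^n$, where in this section $n$ is the least integer with $b^n\ge4^M$. For $M$ large in terms of $\beta$ we have
\begin{equation}\label{sizes}
4^M\le g,\qquad Kg^3\le H,
\end{equation}
and $n\le K$ in the integer case. For $\tau\in\{0,1/g,\dots,(g-1)/g\}$, let
$$
f_\tau=(\mathbf 1_{[0,\tau)}-\tau)*\Phi .
$$

\begin{lem}\label{smooth}
If $\#S\le g$, then
$$
\Delta_\beta(x,S)\le5+2\max_\tau\Big|\sum_{k\in S}f_\tau(\beta^kx)\Big| .
$$
\end{lem}

\begin{proof}
Given an arc $J$, let $J^+$ be an arc with endpoints in $g^{-1}\Z$, possibly the whole circle, which contains the $1/g$-neighbourhood of $J$ and has length at most $|J|+4/g$. Then $\mathbf 1_J\le\mathbf 1_{J^+}*\Phi+g/H$, and $\mathbf 1_{J^+}*\Phi-|J^+|$ is the difference of two of the functions $f_\tau$. Sum over the points $\beta^kx$. Since $\#S\,(4/g+g/H)\le5$, this gives the required upper bound for $\#\{k\in S:\beta^kx\in J\}-|J|\,\#S$. For the lower bound, apply the same argument to the complement of $J$.
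\end{proof}

\begin{lem}\label{general}
For any base $\beta$ and large $M$, there are a function $u_\beta$ as in Theorem \ref{T1} and vectors $\theta_\tau$ such that $f_\tau=\ip{\theta_\tau}{u_\beta}$ and $|\theta_\tau|\le K^2$.
\end{lem}

\begin{proof}
Take
$$
u_\beta(y)=K^{-3/2}\big(h^{-1/2}\cos2\pi hy,\ h^{-1/2}\sin2\pi hy\big)_{1\le h\le H}.
$$
Since $\sum_{h\le H}1/h\le K$, we have $|u_\beta|\le1/K$, and \eqref{hyp} holds. The function $f_\tau$ has mean zero and degree less than $H$, and $|\widehat f_\tau(h)|\le1/(\pi|h|)$. So $f_\tau=\ip{\theta_\tau}{u_\beta}$ for a vector with
$$
|\theta_\tau|^2=4K^3\sum_{h=1}^Hh\,|\widehat f_\tau(h)|^2\le K^4 .
$$
\end{proof}

For an integer base we can do better. A word of digits can occur many times in a short stretch only if it has a short period, and few such words are needed to build a given arc.

\begin{lem}\label{integer}
For an integer base $b$ and large $M$, there are a function $u_b$ as in Theorem \ref{T1} and vectors $\theta_\tau$ such that $f_\tau=\ip{\theta_\tau}{u_b}$ and
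$$
|\theta_\tau|\le5K^{3/2}\big(b(1+\log K)\big)^{1/2}.
$$
\end{lem}

\begin{proof}
For a word $v=v_1\ldots v_j$ in the digits $0,\dots,b-1$, let $I_v\subset[0,1)$ be the corresponding interval of length $b^{-j}$. Let $p(v)$ be the least period of $v$, that is, the least $p\in\{1,\dots,j\}$ such that $v_i=v_{i-p}$ whenever $p<i\le j$. Two visits of an orbit $(b^ky)$ to $I_v$ modulo one are at least $p(v)$ steps apart. Define the $1$-periodic function
$$
U(y)=\Big(p(v)^{1/2}\big(\mathbf 1_{I_v}(y)-|I_v|\big)\Big)_v ,
$$
where $v$ runs over all words of lengths $1,\dots,n$. Put $u_b=\frac15K^{-3/2}\,U*\Phi$.

We first verify \eqref{hyp}. Fix $y\in\R$, $m\le K$ and $|z|\le b^{-3n}$. Let $N_v$ be the number of $k\in\{0,\dots,m-1\}$ with $b^ky-z\in I_v$ modulo one. We claim that
\begin{equation}\label{count}
p(v)N_v\le4K .
\end{equation}
This is clear if $p(v)=1$. Otherwise neither $0$ nor $1$ is an endpoint of $I_v$. Then $I_v+z\subset I_v\cup I_{v'}$, where $v'$ has length $3n$ and $I_{v'}$ is adjacent to $I_v$. The last $2n$ digits of $v'$ are all $0$ or all $b-1$, and $v'$ is not constant. So $p(v')>2n\ge p(v)$. Therefore $N_v\le2(m/p(v)+1)$, and \eqref{count} follows.

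Now $\sum_vN_v=mn\le K^2$ and $\sum_vp(v)|I_v|^2\le\sum_jjb^{-j}\le2$. Hence
$$
\Big|\sum_{k=0}^{m-1}U(b^ky-z)\Big|^2\le\sum_vp(v)N_v^2+m^2\sum_vp(v)|I_v|^2\le6K^3 .
$$
For the other values of $z$ we use $|U|^2\le n^2+2$, which bounds the norm of the same sum by $2K^2$. By \eqref{sizes}, the mass of $\Phi$ on those values is at most $1/K$. So
$$
\Big|\sum_{k=0}^{m-1}(U*\Phi)(b^ky)\Big|\le\sqrt6\,K^{3/2}+2K\le5K^{3/2},
$$
which is \eqref{hyp}.

Let $\tau=0.\tau_1\ldots\tau_n$ in base $b$. The interval $[0,\tau)$ is the disjoint union of the intervals $I_v$ with $v$ in
$$
\mathcal S=\{\tau_1\ldots\tau_{j-1}a:\ 1\le j\le n,\ 0\le a<\tau_j\}.
$$
So $f_\tau=\ip{\theta_\tau}{u_b}$, where $\theta_\tau$ has coordinate $5K^{3/2}p(v)^{-1/2}$ for $v\in\mathcal S$ and $0$ otherwise.

Fix $p$. At most $b-1$ words of $\mathcal S$ have length $p$. Suppose that $\tau_1\ldots\tau_{j-1}a\in\mathcal S$ has period $p<j$. Then $\tau_i=\tau_{i-p}$ for $p<i<j$, and $\tau_{j-p}=a\ne\tau_j$. So $j$ is the first index at which the period $p$ fails in $\tau_1\ldots\tau_n$, and this determines the word. Thus at most $b$ words of $\mathcal S$ have $p(v)=p$. It follows that $\sum_{v\in\mathcal S}1/p(v)\le b(1+\log n)$, as required.
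\end{proof}

We summarize what is needed for the final construction.

\begin{prop}\label{stage}
For each finite set $\B$ of real algebraic numbers greater than $1$, there are constants $M_0(\B)$ and $C(\B)$ with the following property. Let $M\ge M_0(\B)$ and $0\le T<T'\le2^M$ be integers, and let $I$ be a dyadic interval of generation $T$. Then there is a probability measure $\nu$ on $I$, with constant density on each dyadic interval of generation $T'$, such that:
\begin{enumerate}
\item $\nu(J)\le2^{1+(t-T)/M}|J|/|I|$ for every dyadic $J\subset I$ of generation $t\le T'$.
\item For all $x\in\operatorname{supp}\nu$, $\beta\in\B$ and $t\in[T,T']$,
$$
\Delta_\beta\big(x,\{k:2^T\le\beta^k<2^t\}\big)\le C(\B)M^3 .
$$
If $\beta$ is an integer, $M^3$ can be replaced by $M^{5/2}(\log M)^{1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem \ref{T1} with $K=7M$. Take $u_\beta$ and $\Theta_\beta=\{\theta_\tau\}$ from Lemma \ref{integer} if $\beta$ is an integer, and from Lemma \ref{general} otherwise. By \eqref{sizes}, $\#\Theta_\beta\le g\le2^K$. For large $M$, the set of indices in part 2 has at most $2^M/\log_2\beta+1\le4^M\le g$ elements. So Lemma \ref{smooth} applies.
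\end{proof}

\section{Proofs of Corollary \ref{C2} and Theorem \ref{T3}}

We begin with Theorem \ref{T3}. Enumerate the real algebraic numbers greater than $1$, and let $\B_r$ consist of the first $r$ of them. Put $M_i=2^i$ and $T_i=2^{M_i}$. For large $i$, let $r_i$ be the largest $r\le i$ such that
$$
M_0(\B_r)\le M_i\qquad\text{and}\qquad C(\B_r)\le i^{1/4}.
$$
Then $r_i\to\infty$. Choose $i_0$ so large that $r_i$ is defined for all $i\ge i_0$, and that the given interval contains the closure of a dyadic interval $I_0$ of generation $T_{i_0-1}$.

Give $I_0$ mass one. Suppose that the mass has been distributed among the dyadic intervals of generation $T_{i-1}$. In each such interval $I$ of positive mass, distribute its mass among the subintervals of generation $T_i$ according to Proposition \ref{stage}, applied with $\B=\B_{r_i}$, $M=M_i$, $T=T_{i-1}$ and $T'=T_i$. Let $\mathcal K_i$ be the union of the closures of the intervals of generation $T_i$ that receive positive mass, and put $\mathcal K=\bigcap_i\mathcal K_i$. This is a compact set, and the assigned masses define a probability measure $\nu_\infty$ on it.

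A dyadic interval $J$ of generation $t\in[T_{i-1},T_i]$ is assigned mass at most $2^{\varphi(t)}|J|/|I_0|$, where
$$
\varphi(t)=i+\sum_{l=i_0}^{i-1}\frac{T_l-T_{l-1}}{M_l}+\frac{t-T_{i-1}}{M_i}.
$$
Since $M_i\to\infty$ and $i=o(T_{i-1})$, we have $\varphi(t)=o(t)$. An interval of length $2^{-t}$ meets the closures of at most three dyadic intervals of generation $t$. Hence for each $s<1$ there is $C_s$ such that $\nu_\infty(J)\le C_s|J|^s$ for all intervals $J$. By the mass distribution principle \cite[Chapter 4]{Fa}, $\mathcal K$ has Hausdorff dimension one.

Now fix $\beta$, and choose $i_1\ge i_0$ such that $\beta\in\B_{r_l}$ for all $l\ge i_1$. Let $x\in\mathcal K$, let $N$ be large, and define $i$ by $T_{i-1}<N\log_2\beta\le T_i$. Split the indices $0\le k<N$ according to the interval $[T_{l-1},T_l)$ that contains $k\log_2\beta$. The function $\Delta_\beta(x,\cdot)$ is subadditive over disjoint sets. The indices with $k\log_2\beta<T_{i_1-1}$ contribute at most their number $C_\beta$, which does not depend on $x$ or $N$. Proposition \ref{stage} gives
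$$
ND_N(\beta,x)\le C_\beta+\sum_{l=i_1}^il^{1/4}M_l^3\le C_\beta+2\,i^{1/4}M_i^3 .
$$
If $\beta$ is an integer, it gives in the same way
$$
ND_N(\beta,x)\le C_\beta+2\,i^{3/4}M_i^{5/2}.
$$
Finally, $M_i=2\log_2T_{i-1}\le2\log_2(N\log_2\beta)$ and $i=\log_2M_i$. So the two bounds are
$$
O\big((\log N)^3(\log\log N)^{1/4}\big)\qquad\text{and}\qquad O\big((\log N)^{5/2}(\log\log N)^{3/4}\big),
$$
uniformly for $x\in\mathcal K$. Theorem \ref{T3} follows.

For Corollary \ref{C2}, run the same construction with the given set $\B$ at every stage. The factor $l^{1/4}$ is then replaced by the constant $C(\B)$, and the first bound becomes $O((\log N)^3)$. \qed

\section{Remarks and questions}

\begin{enumerate}
\item The exponent $5/2$ is the sum of $3/2$, from Lemma \ref{integer}, and $1$, from Theorem \ref{T1}. The second contribution comes from the choice $\lambda=c_1/K$, which we need in order to keep the factors $\rho_i$ positive everywhere. Is there an absolutely normal number which attains the bound of Theorem A in every integer base? The exact order in Korobov's problem remains unknown even for one base.

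\item Algebraicity was used only in Section 2 and in Lemma \ref{net}. Without the separation of frequencies, the conditional covariance of a window may depend on earlier digits of $x$, and the vectors $\theta_l$ in Lemma \ref{tail} would no longer be deterministic. Does Corollary \ref{C2} hold for every real base $\beta>1$? More generally, given a sequence with $n_{k+1}/n_k\ge q>1$, is there always an $x$ for which $(n_kx)$ has discrepancy $O((\log N)^C/N)$?

\item We have not studied the cost of computing the digits of a point of $\mathcal K$. The vector $S_i$ has a number of coordinates which is a power of $N$, and only boundedly many blocks of $O(\log N)$ digits enter each step. It is natural to ask for a deterministic algorithm which produces the first $N$ digits of such a number in time polynomial in $N$.

\item Can one require in addition that the orbit of $x$ under the Gauss map have discrepancy $O(N^{-1+\varepsilon})$, for every $\varepsilon>0$, with respect to the Gauss measure? This would seem to need a substitute for Lemma \ref{window} that compares continued fraction digits with digits in an integer base.
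\end{enumerate}

\end{document}
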